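\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Periodic Walks and the Spectral Form Factor\\ of Random Regular Graphs at the Heisenberg Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oren and Smilansky conjectured that, on a random $d$-regular graph with $V$ vertices, the variance-to-mean ratio of the number of periodic non-backtracking walks of period $t\sim\tau V$ is given by the form factor of the Circular Orthogonal Ensemble. We prove their formula for random Ramanujan graphs of every fixed degree $d\ge3$, on both the ramp and the plateau, for all periods outside a set of density zero. We also prove that the fluctuations are Gaussian. The same statements hold for the unconditioned ensemble once the eigenvalues outside the Kesten--McKay band are discarded. Thus the form factor, without smoothing in time, is exponentially distributed with the mean predicted by Random Matrix Theory. This law is seen both at one time across the ensemble and on one graph as time varies.
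\end{abstract}

\section{Introduction and preliminaries}

A regular graph is one of the simplest systems with an exact trace formula. Oren, Godel and Smilansky \cite{OGS} expressed its spectral density through the numbers $P_t$ of $t$-periodic non-backtracking walks (nb-walks), in order to relate the statistics of these numbers to Random Matrix Theory. Their programme led to a precise conjecture \cite{OS2,OS3}: for a random $d$-regular graph on $V$ vertices,
\begin{equation}\label{conj}
\frac1V\,\frac{\var P_t}{\E P_t}\longrightarrow F_{COE}(\tau)\qquad\text{as } V\to\infty,\quad t/V\to\tau .
\end{equation}
Here $F_{COE}$ is an explicit average of the form factor of the Circular Orthogonal Ensemble (COE). Periods of order $V$ are on the scale of the Heisenberg time, at which the trace formula resolves individual eigenvalues.

The local eigenvalue statistics of these graphs, studied numerically in \cite{JMRR}, were recently proved to be those of the Gaussian Orthogonal Ensemble \cite{OAI,HHW}. This does not decide (\ref{conj}). The variance of $P_t$ is a sum over all $V^2$ pairs of eigenvalues, which must be evaluated with an error $o(V)$, and local statistics describe only $O(V)$ of the pairs. Smoothing over a window of order $V$ in $t$ suppresses the other pairs, but at a single period they matter. For example, a spectrum which is symmetric about zero can have the correct local statistics at every non-zero energy, and yet contribute nothing to $P_t$ for odd $t$.

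In this paper we control the distant pairs, and the distant $k$-tuples as well. We obtain (\ref{conj}), together with a central limit theorem, for almost all periods.

\subsection{Definitions}

Fix $d\ge3$ and put $q=d-1$ and $I=[-2\sqrt q,2\sqrt q]$. Let $\G$ be uniformly distributed in the set $\G_{V,d}$ of simple $d$-regular graphs on $V$ vertices, where $dV$ is even. Its adjacency matrix $A$ has eigenvalues $d=\mu_0\ge\dots\ge\mu_{V-1}$. We fix real orthogonal eigenvectors $u_j$ with $\sum_xu_j(x)^2=V$ and $u_0\equiv1$. The graph is \emph{Ramanujan} if $\mu_j\in I$ for all $j\ge1$. For $\mu_j\in I$ write $\mu_j=2\sqrt q\cos\phi_j$ with $\phi_j\in[0,\pi]$. In the variables $\mu$ and $\phi$ the Kesten--McKay density is
\[
\rho(\mu)=\frac d{2\pi}\frac{\sqrt{4q-\mu^2}}{d^2-\mu^2},\qquad
\varrho(\phi)=\frac{2dq}{\pi}\frac{\sin^2\phi}{d^2-4q\cos^2\phi}.
\]
We write $g(z)=\int_I\rho(\mu)(\mu-z)^{-1}d\mu$ and $g_V(z)=V^{-1}\tr(A-z)^{-1}$.

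For continuous $f:[0,\pi]\to\mathbb C$ define
\[
Z_t(f)=\frac1{\sqrt V}\sum_{\mu_j\in I}f(\phi_j)e^{it\phi_j}.
\]
The unsmoothed \emph{form factor} of the graph is $|Z_t(1)|^2$. The number of $t$-periodic nb-walks is $P_t=\tr Y^t$, where $Y$ is the Hashimoto matrix. For a Ramanujan graph the Bass identity gives \cite{OGS}
\begin{equation}\label{bass}
P_t=q^t+2\sqrt{Vq^t}\,\Re Z_t(1)+1+\tfrac12(d-2)V\bigl(1+(-1)^t\bigr).
\end{equation}

The COE form factor is $K(s)=2s-s\log(1+2s)$ for $0\le s\le1$, and $K(s)=2-s\log\frac{2s+1}{2s-1}$ for $s\ge1$. Set
\[
\sigma_\tau^2(f)=\int_0^\pi|f(\phi)|^2K\Bigl(\frac{|\tau|}{2\pi\varrho(\phi)}\Bigr)\varrho(\phi)\,d\phi,
\qquad F_{COE}(\tau)=2\sigma_\tau^2(1).
\]
This $F_{COE}$ is the function proposed in \cite{OS3}. Throughout, $0<\tau_1<\tau_2$ are arbitrary fixed numbers and $\T=\Z\cap[\tau_1V,\tau_2V]$.

\subsection{Background}

For periods up to a small multiple of $\log V$, the counts are governed by the Poisson law of short cycles \cite{Joh}. Mesoscopic statistics of random regular graphs are studied in \cite{Lee}, and traces of Grover walks on random lifts at growing times in \cite{NS}. For Wigner matrices, \cite{CES} establishes the form factor up to intermediate times. Prange \cite{Pra} argued that the form factor of a chaotic system is not self-averaging, because the trace of the propagator should be Gaussian.

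We use three known facts about $\G_{V,d}$.

\medskip\noindent
(F1) \emph{The local law} \cite[Theorems 1.2, 1.4 and 4.2]{HY}. There are $c_0>0$, a sequence $\ell_V=V^{o(1)}$, and events $\Omega$ with $\PP(\Omega^c)=O(V^{-3/4})$, on which the following hold.
\begin{itemize}
\item[(a)] $\|u_j\|_\infty\le\ell_V$ for all $j$, and each subinterval of $I$ of length $1/V$ contains at most $\ell_V$ eigenvalues.
\item[(b)] The empirical distribution function of the eigenvalues is within $V^{-c_0}$ of that of $\rho$.
\item[(c)] Call a vertex together with its neighbours a \emph{star}. On all but $V^{1/2}$ stars, the entries of $(A-z)^{-1}$ are within $V^{-c_0}$ of their values on the $d$-regular tree, for $\Re z\in I$ and $V^{-1/2}\le\Im z\le1$.
\end{itemize}

\noindent
(F2) \emph{Bulk universality} \cite{OAI,HHW}. For each $\lambda$ in the interior of $I$, the points $V\rho(\lambda)(\mu_j-\lambda)$ converge in law, in the vague topology, to the $\mathrm{Sine}_1$ process $\omega$ of intensity one.

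\medskip\noindent
(F3) \emph{Edge universality} \cite{HMY}. Both $V^{2/3}(\mu_1-2\sqrt q)$ and $V^{2/3}(-\mu_{V-1}-2\sqrt q)$ converge to scaled Tracy--Widom laws. The probability that $\G$ is Ramanujan has a positive limit.

\medskip
We also use classical properties of the COE \cite{Meh,Haa}. An $n\times n$ COE matrix has the form $U=O^T\diag(e^{i\theta_j})O$, where $O$ is Haar orthogonal and independent of the $\theta_j$. Its law is invariant under $U\mapsto B^TUB$ for unitary $B$, and
\begin{equation}\label{coe}
\E|\tr U^t|^2\le2\min(|t|,n)\qquad(t\ne0).
\end{equation}
The points $n\theta_j/2\pi$ converge to $\omega$, with convergence of the moments of local statistics. The process $\omega$ is simple, stationary and ergodic, and its structure factor is $K(|s|)$. For both the COE and $\omega$, the number of points in an interval of $L$ mean spacings has variance $O(\log(2+L))$.

\subsection{Results}

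\begin{theorem}\label{thm1}
Let $\G$ be uniformly distributed among the Ramanujan graphs in $\G_{V,d}$. There are deterministic sets $\T'\subset\T$ with $|\T\setminus\T'|=o(V)$ such that, whenever $t\in\T'$ and $t/V\to\tau$,
\[
\frac1V\,\frac{\var P_t}{\E P_t}\longrightarrow F_{COE}(\tau),\qquad
\frac{P_t-q^t}{\sqrt{Vq^t}}\Longrightarrow\mathcal N\bigl(0,F_{COE}(\tau)\bigr).
\]
\end{theorem}

Eigenvalues outside $I$ must be excluded in some way. By (F3), with probability bounded below there is one which contributes at least $\exp(cV^{2/3})$ to $q^{-t/2}P_t$. So for even $t\in\T$ the ratio in (\ref{conj}) diverges on the full ensemble. In \cite{OS3} these contributions are subtracted. The next theorem covers that convention as well. Let $\mathcal Z$ be a standard complex Gaussian variable, with $\E|\mathcal Z|^2=1$.

\begin{theorem}\label{thm2}
Let $f$ be continuous, and let $\G$ be uniformly distributed either in $\G_{V,d}$ or among its Ramanujan members.
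\begin{itemize}
\item[(i)] There are deterministic sets $\T'\subset\T$ with $|\T\setminus\T'|=o(V)$ such that, whenever $t\in\T'$ and $t/V\to\tau$,
\[
Z_t(f)\Longrightarrow\sigma_\tau(f)\mathcal Z,\qquad \E|Z_t(f)|^2\longrightarrow\sigma_\tau^2(f).
\]
\item[(ii)] The random measure $|\T|^{-1}\sum_{t\in\T}\delta_{(t/V,\,Z_t(f))}$ converges weakly, in probability, to the law of $(\tau,\sigma_\tau(f)\mathcal Z)$, where $\tau$ is uniform in $[\tau_1,\tau_2]$ and independent of $\mathcal Z$.
\end{itemize}
\end{theorem}

The conjecture as posed allows no exceptional periods, and we do not prove that $\T'=\T$.

The proof resamples a large but fixed number of pairs of edges. At one random edge, eigenvectors with different energies are independent up to an error $V^{-c}$, which by itself is far too large. However, the new local spectrum is almost entirely a sum of terms that each involve at least $r$ of the resampled pairs, with $r$ as large as we wish. For these terms the error becomes $V^{-rc}$ and can be summed over the whole spectrum. The remainder is small at most times, by Bessel's inequality.

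Section 2 introduces the resampling and computes the smoothed form factor. Section 3 obtains the decomposition just described, and Section 4 derives the Gaussian law from it. Section 5 deduces the theorems. The eigenvector estimate is proved in the Appendix.

\section{Switchings and local densities}

\subsection{Switchings}

Fix $M\ge1$. Given $\G$, choose independent uniform directed edges $(x_a,y_a)$ and $(x_a',y_a')$ for $a=1,\dots,M$. We write $\E_*$ for the expectation over this choice. With probability $1-O(1/V)$ the $4M$ endpoints are distinct and span no other edges. In that case replace the chosen edges by $(x_a,y_a')$ and $(x_a',y_a)$. Otherwise do nothing. This is an involution on graphs with marked edges, so the new graph $\G'$ forms an exchangeable pair with $\G$. Primed spectral quantities refer to $\G'$.

When the switching is performed,
\[
A'=A-2\sum_a\bigl(v_{a+}v_{a+}^T-v_{a-}v_{a-}^T\bigr),\qquad
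v_{a\pm}=\tfrac12\bigl(\delta_{x_a}-\delta_{x'_a}\pm(\delta_{y_a}-\delta_{y'_a})\bigr).
\]
Let $\zeta_j\in\R^{2M}$ have components $\langle v_{a\pm},u_j\rangle$. In the diagonal matrices below, the upper sign belongs to the indices $a+$. We have
\begin{equation}\label{secular}
\frac{\det(A'-z)}{\det(A-z)}=(-4)^M\det\Phi(z),\qquad
\Phi(z)=\diag(\mp\tfrac12)+\frac1V\sum_{j\ge1}\frac{\zeta_j\zeta_j^T}{\mu_j-z}.
\end{equation}
For $j\ge1$, the eigenvalue equation gives exactly $\E_*\zeta_j\zeta_j^T=D(\mu_j)$, where $D(\mu)=\diag(1\pm\mu/d)$. For $\mu_j\in I$ we call $\xi_j=D(\mu_j)^{-1/2}\zeta_j$ the \emph{mark} of $\mu_j$. The components $a\pm$ of all the marks form \emph{block} $a$. Given $\G$, the $M$ blocks are independent.

\begin{proposition}\label{waves}
The event $\Omega$ in (F1) can be chosen so that for every $p\ge1$ there is $c_p>0$ with the following property. Let $k$ be any fixed integer and let $\G\in\Omega$. Suppose that $\mu_{j_1},\dots,\mu_{j_k}\in I$, with repetitions allowed, are covered by $p$ intervals of length $V^{-1/2}$. Then, for a uniform directed edge $(x_0,x_1)$ and any $e_l\in\{0,1\}$,
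\[
\E_*\prod_{l=1}^ku_{j_l}(x_{e_l})=\E\prod_{l=1}^k\gamma_{j_l}(e_l)+O_{k,p}(V^{-c_p}).
\]
Here the $(\gamma_j(0),\gamma_j(1))$ are independent centred Gaussian pairs with variances $1$ and covariance $\mu_j/d$.
\end{proposition}

So the joint moments of such marks are those of independent standard Gaussian vectors, up to $O(V^{-c_p})$. A qualitative Gaussian wave theorem is due to Backhausz and Szegedy \cite{BS}. He, Huang and Wang \cite{HHW} obtained a polynomial rate for fourth moments in the bulk. We need all moments, up to the ends of $I$, and it is essential that $c_p$ does not depend on $k$.

\subsection{Clusters of eigenvalues}

For $\lambda\in I$ let $N(\lambda)=\sum_{\mu_j\in I}w_j$, where $w_j=(1+V^2(\mu_j-\lambda)^2)^{-1}$. Let $N_*$ be the largest number of eigenvalues in a subinterval of $I$ of length $1/V$.

\begin{lemma}\label{cluster}
For each $k$ we have $\sup_{\lambda\in I}\E[N(\lambda)^k1_\Omega]=O(1)$. Moreover $\E[N_*1_{\Omega^c}]\to0$.
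\end{lemma}

\begin{proof}
Take $M=1$, $z=\lambda+i/V$ and $R=|\det(A'-z)/\det(A-z)|$. We have $\Im\Phi(z)\ge\sum_{\mu_j\in I}w_j\zeta_j\zeta_j^T$. Given $\G\in\Omega$, this sum has mean at least $cN$ times the identity. By Proposition \ref{waves} its entries have variance $O(N+V^{-c_2}N^2)$. The singular values of $\Phi$ are at least the smallest eigenvalue of $\Im\Phi$. By (\ref{secular}) and Chebyshev's inequality there is therefore $L_0$ such that, for large $V$,
\[
\PP(R\le1\mid\G)\le\tfrac1{10}\qquad\text{if }\G\in\Omega\text{ and }N\ge L_0 .
\]
By interlacing, a switching changes the number of eigenvalues in any interval by at most $2$, so $|N-N'|\le2$. Exchanging $\G$ and $\G'$ inverts $R$. Hence for $L\ge L_0+2$,
\begin{align*}
\tfrac9{10}\bigl(\PP(N\ge L)-\PP(\Omega^c)\bigr)&\le\PP(N\ge L,R>1)=\PP(N'\ge L,R<1)\\
&\le\tfrac1{10}\PP(N\ge L-2)+\PP(\Omega^c).
\end{align*}
Iteration gives $\PP(N\ge L)=O(3^{-L}+V^{-3/4})$. Since $N=O(\ell_V)$ on $\Omega$, the first claim follows.

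In the pairing model, the number of eigenvalues in a given interval deviates from its mean by more than $V^{3/5}$ with probability at most $2\exp(-cV^{1/5})$ \cite[Theorem 2.19]{Wor}. The pairing is simple with probability bounded below. So (F1a) forces the mean to be $O(V^{3/5})$ for subintervals of $I$ of length $1/V$. A union bound gives $N_*=O(V^{3/5})$ with probability $1-O(V^{-2})$, and $V^{3/5}\PP(\Omega^c)\to0$.
\end{proof}

For random sequences put $\|W\|_\T^2=V^{-1}\sum_{t\in\T}\E|W_t|^2$. Divide $[0,\pi]$ into equal intervals $\Delta$ of length about $1/V$. Majorizing by a Fej\'er kernel gives
\[
\sum_{t\in\T}\Bigl|\sum_ja_je^{it\phi_j}\Bigr|^2\le CV\sum_\Delta\Bigl(\sum_{\phi_j\in\Delta}|a_j|\Bigr)^2 .
\]
By Lemma \ref{cluster}, every continuous $f$ therefore satisfies
\begin{equation}\label{sieve}
\limsup_{V\to\infty}\|Z(f)\|_\T^2\le C\int_0^\pi|f|^2d\phi .
\end{equation}
Thus, in Lemma \ref{smooth} and Proposition \ref{key} below, it suffices to treat smooth test functions supported in the interior of a compact interval $J\subset(0,\pi)$.

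\subsection{The smoothed form factor}

Fix a real $h\in C_c^\infty(\R)$ with $\int h=0$ such that $\hat h(\tau)=\int h(y)e^{-i\tau y}dy$ has no zero in $[\tau_1,\tau_2]$. The derivative of a narrow bump will do. Define the local density
\[
X(\phi)=\sum_{\mu_j\in I}h\bigl(V(\phi_j-\phi)\bigr).
\]
For $f$ smooth and supported in $J$, and $t\in\T$, a change of variables in each term gives
\begin{equation}\label{W}
W_t:=\sqrt V\int f(\phi)e^{it\phi}X(\phi)\,d\phi=\hat h(t/V)Z_t(f)+O(V^{-1/2}).
\end{equation}
By (F2), $X(\phi)$ converges in law to $\sum_{x\in\omega}h_\phi(x)$, where $h_\phi(x)=h(-x/\varrho(\phi))$. Since $\int X^2d\phi\le CN_*$, Lemma \ref{cluster} shows that $X^2$ is uniformly integrable with respect to $d\phi\otimes\PP$.

\begin{lemma}\label{smooth}
For continuous $f$ and each interval $\Delta\subset[\tau_1,\tau_2]$,
\[
\frac1V\sum_{t/V\in\Delta}|Z_t(f)|^2\longrightarrow\int_\Delta\sigma^2_\tau(f)\,d\tau\qquad\text{in }L^1(\PP).
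\]
\end{lemma}

\begin{proof}
By Parseval's identity, for fixed $y$,
\[
\frac1V\sum_{t\in\Z}|W_t|^2e^{-ity/V}=2\pi\int(fX)(\phi+y/V)\,\overline{(fX)(\phi)}\,d\phi .
\]
Up to $o(1)$ in $L^1$, the right side equals $2\pi\int|f|^2\Xi_L\,d\phi$ for any fixed $L$, where
\[
\Xi_L(\phi)=\frac1L\int_0^LX\Bigl(\phi+\frac{y+y'}V\Bigr)X\Bigl(\phi+\frac{y'}V\Bigr)dy'.
\]
Let $V\to\infty$ and then $L\to\infty$. By (F2), uniform integrability and the ergodicity of $\omega$, $\Xi_L$ converges in $L^1(J\times\PP)$ to the corresponding covariance for $\omega$. That covariance is
\[
\frac1{2\pi}\int|\hat h(\tau)|^2\varrho(\phi)K\Bigl(\frac{|\tau|}{2\pi\varrho(\phi)}\Bigr)e^{-i\tau y}d\tau .
\]
By Fourier inversion and dominated convergence, $V^{-1}\sum_t\chi(t/V)|W_t|^2\to\int\chi|\hat h|^2\sigma_\tau^2(f)\,d\tau$ in $L^1$ for all $\chi\in C_c^\infty$. Approximate $1_\Delta|\hat h|^{-2}$ from above and below, and use (\ref{W}).
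\end{proof}

\section{Loss of memory under switchings}

\subsection{The microscopic limit}

Label the points of $\omega$ as $\dots<x_{-1}<0\le x_0<\dots$, and give them independent standard Gaussian marks $\xi_i\in\R^{2M}$. For $\phi\in J$ define $\alpha\in(0,\pi/2)$ by $\cot\alpha=(d-2)/(2\sqrt q\sin\phi)$, and put
\begin{equation}\label{limit}
\Phi_\infty(w)=\diag(\mp\pi\cot\alpha)+\lim_{R\to\infty}\sum_{|x_i|\le R}\frac{\xi_i\xi_i^T}{x_i-w}.
\end{equation}
The limit exists in probability, locally uniformly in $w$, by the number variance bound and the independence of the marks. The determinant is not identically zero, because $\Im\Phi_\infty>0$ in the upper half-plane. Let $\omega'$ be obtained from $\omega$ by adding the zeros of $\det\Phi_\infty$ and removing its poles. Set $X'_\infty=\sum_{x\in\omega'}h_\phi(x)$.

For one switching, such a marked limit appears in \cite{HHW}. We derive the version we need.

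\begin{lemma}\label{micro}
Let $\phi$ be uniform in $J$ and independent of $\G$ and the chosen edges. Put $\lambda=2\sqrt q\cos\phi$. Then $\phi$, the marked points $(V\rho(\lambda)(\mu_j-\lambda),\xi_j)$, and $X'(\phi)$ converge jointly in law to $\phi$, the marked process $\omega$, and $X'_\infty$.
\end{lemma}

\begin{proof}
The marked points converge by (F2) and Proposition \ref{waves}. Write $\rho=\rho(\lambda)$, $x_j=V\rho(\mu_j-\lambda)$ and $k_L(x)=x/(x^2+\rho^2L^2)$. Then
\begin{equation}\label{split}
\rho^{-1}\Phi\Bigl(\lambda+\frac w{V\rho}\Bigr)=B_L+\sum_{j\ge1}\Bigl[\frac{\zeta_j\zeta_j^T}{x_j-w}-D(\mu_j)k_L(x_j)\Bigr],
\end{equation}
where, with $z_L=\lambda+iL/V$,
\[
\rho B_L=\diag\Bigl(\mp\tfrac12\pm\tfrac1d+\Re\bigl[(1\pm z_L/d)g_V(z_L)\bigr]\Bigr)+o(1).
\]

Fix $L$ and let $w$ range over a bounded set. On $\Omega$ there are $o(V)$ eigenvalues outside $I$. They have $|x_j|\ge cV$, so they contribute $o(1)$ in mean to (\ref{split}). The other terms with $|x_j|>R$ add up to
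\[
\sum\frac{\zeta_j\zeta_j^T-D(\mu_j)}{x_j}+O_L\Bigl(\sum\frac{1+|\zeta_j|^2}{x_j^2}\Bigr).
\]
The first sum is centred, with conditional variance $O(\sum x_j^{-2}+V^{-c_2}(\sum|x_j|^{-1})^2)$. By Lemma \ref{cluster}, this variance and the second sum both have mean $O(1/R)+o(1)$ on $\Omega$. So the sum in (\ref{split}) converges in law to the corresponding sum over $\omega$. In that sum, the principal value $\sum_ik_L(x_i)$ tends to zero in probability as $L\to\infty$, by the number variance bound.

It remains to find the limit of $B_L$ as $V\to\infty$ and then $L\to\infty$. The function $\rho_L(\lambda)=\pi^{-1}\Im g_V(\lambda+iL/V)$ is a probability density on $\R$. By (F2) and the law of large numbers for $\omega$, we have $\E(\rho(\lambda)-\rho_L(\lambda))_+\to0$ for every $\lambda$. Hence
\[
\E\|\rho_L-\rho\|_{L^1}=2\,\E\int(\rho-\rho_L)_+\,d\lambda\to0 .
\]
The weak $L^1$ bound for the Hilbert transform now shows that, in probability,
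\[
g_V(z_L)\to g(\lambda+i0)=\frac{-(d-2)\lambda+id\sqrt{4q-\lambda^2}}{2(d^2-\lambda^2)} .
\]
Substitution gives $B_L\to D(\lambda)\diag(\mp\pi\cot\alpha)$. Thus (\ref{split}) converges to $D(\lambda)^{1/2}\Phi_\infty D(\lambda)^{1/2}$. The rescaled eigenvalues of $A'$ converge to $\omega'$ by (\ref{secular}) and Hurwitz's theorem.
\end{proof}

\subsection{Periodic orbits of the circular ensemble}

The same limit arises from the COE, where loss of memory can be read off from the periodic orbit expansion. An orbit of length $t$ visits each of $n$ sites an integer number of times, and these integers cannot all be equal if $t/n\notin\Z$. This use of a non-integer filling is in the spirit of Lieb, Schultz and Mattis \cite{LSM}.

For $S\subset\{1,\dots,M\}$ let $\mathcal F_S$ be generated by $\omega$ and the blocks in $S$.

\begin{lemma}\label{memory}
Fix $\phi$ with $\alpha/\pi$ irrational. There is a bounded sequence $\delta(m)\to0$, independent of $M$, such that
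\[
\E\bigl(\E[X'_\infty\mid\mathcal F_S]^2\bigr)\le\delta(M-|S|).
\]
\end{lemma}

\begin{proof}
Put $m=M-|S|$. The left side is $\E X'_\infty X''_\infty$, where $X''_\infty$ is obtained by resampling the $m$ blocks outside $S$.

Let $U$ be an $n\times n$ COE matrix. For $\beta\in\R^n$ put $U_\beta=e^{i\diag\beta}Ue^{i\diag\beta}$, which is again a COE matrix. Suppose that $\beta$ equals $(-\alpha,\alpha)$ on each of $M$ pairs of coordinates and vanishes elsewhere. Let $x_j=n\theta_j/2\pi\in(-n/2,n/2]$. Let $\xi_j$ be $\sqrt n$ times the restriction of the $j$th eigenvector of $U$ to these coordinates. Use the finite rank determinant formula and the identity $(e^{2iy}-1)^{-1}=-\frac12-\frac i2\cot y$. They show that the ratio of the characteristic polynomials of $U_\beta$ and $U$, at $e^{2\pi iw/n}$, is a constant times the determinant of
\[
\diag(\mp\pi\cot\alpha)+\sum_j\xi_j\xi_j^T\,\frac\pi n\cot\frac{\pi(x_j-w)}n .
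\]
This matrix converges in law to (\ref{limit}). Indeed, finitely many marks converge to independent Gaussians. The matrices $\xi_j\xi_j^T$ have the identity as mean, and covariances $O(1/n)$ for different $j$. The mean part of the tail $|x_j|>R$ is small because the cotangent is odd and the number variance is logarithmic.

Put $X_n(U)=\sum_jh_\phi(x_j)$. Take two such vectors $\beta',\beta''$ which share $|S|$ pairs of coordinates and otherwise have disjoint supports. Applying the convergence to all the pairs at once gives
\[
\E X'_\infty X''_\infty=\lim_{n\to\infty}\E X_n(U_{\beta'})X_n(U_{\beta''}).
\]

Let $\tilde h(s)=\int h_\phi(x)e^{-2\pi isx}dx$. Poisson summation gives $X_n(U)=n^{-1}\sum_{t\ne0}\tilde h(t/n)\tr U^t$. For $t>0$, group the periodic orbits in $\tr U^t$ by the numbers $k_i$ of visits to the sites $i$:
\[
\tr U_\beta^t=\sum_{k_1+\dots+k_n=t}e^{2i\langle\beta,k\rangle}F_k(U).
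\]
For $t<0$ take complex conjugates, so that $k_i\le0$. The $F_k$ are orthogonal, because $U_\beta$ and $U$ have the same law. Define a measure on $\Z^n$ by
\[
\nu_n(k)=n^{-2}|\tilde h(t/n)|^2\,\E|F_k|^2,\qquad t=\textstyle\sum_ik_i .
\]
It is invariant under permutations of the sites, and its mass is bounded by (\ref{coe}). The vector $\beta'-\beta''$ has $2m$ entries $\alpha$ and $2m$ entries $-\alpha$. Averaging over their positions yields
\begin{equation}\label{corr}
\E X_n(U_{\beta'})X_n(U_{\beta''})=\sum_k\nu_n(k)\Bigl|\frac1n\sum_{l=1}^ne^{2i\alpha k_l}\Bigr|^{4m}+O(m^2/n).
\end{equation}

Differentiating $\tr U_\beta^t$ in $\beta_1$, and using the fourth moments of a uniform unit vector, we find
\[
\sum_{k_1+\dots+k_n=t}k_1^2\,\E|F_k|^2=t^2\,\E|(U^t)_{11}|^2=t^2\,\frac{2n+\E|\tr U^t|^2}{n(n+2)}\le\frac{4t^2}n .
\]
So $n^{-1}\sum_lk_l^2$ has bounded integral against $\nu_n$. Also, by (\ref{coe}), the $k$ for which $t/n$ is within $\varepsilon$ of $\Z$ have mass $O(\varepsilon)+o(1)$.

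Outside a set of mass $O(\varepsilon)+o(1)$, the empirical law of $k_1,\dots,k_n$ therefore has second moment at most $1/\varepsilon$ and mean at distance at least $\varepsilon$ from $\Z$. Such laws on $\Z$ form a compact set which contains no point mass. Since $\alpha/\pi$ is irrational, their characteristic functions at $2\alpha$ have modulus at most some $b_\varepsilon<1$. The limit of (\ref{corr}) is thus at most $C(\varepsilon+b_\varepsilon^{4m})$ for every small $\varepsilon>0$.
\end{proof}

\subsection{Approximation by polynomials involving many blocks}

Consider products of Hermite polynomials in the components of the marks. The \emph{width} of such a product is the number of blocks on which it depends.

\begin{proposition}\label{approx}
Given $r$ and $\varepsilon>0$, there are constants $M,L$ and real random functions $Q(\phi)$, $\phi\in J$, such that
\begin{equation}\label{XQ}
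\limsup_{V\to\infty}\E\int_J|X'(\phi)-Q(\phi)|^2d\phi\le\varepsilon^2 .
\end{equation}
Here $Q=0$ if $\G\notin\Omega$. Otherwise $Q(\phi)$ is a linear combination of Hermite products of width at least $r$, in the marks $\xi_j$ with $|\phi_j-\phi|\le L/V$. The coefficients depend only on $\G$ and $\phi$. The coefficients, the degrees and the number of terms are bounded uniformly in $V,\G,\phi$.
\end{proposition}

\begin{proof}
Expand $X'_\infty$ in Hermite products, conditionally on $\omega$. As in the theory of noise sensitivity \cite{BKS}, let $S$ be a uniformly random set of blocks. A product of width $w$ survives conditioning on $\mathcal F_S$ with probability $2^{-w}$. By Lemma \ref{memory}, the part of width less than $r$ has squared norm at most $2^r\,\E\,\delta(M-|S|)$. This tends to zero as $M\to\infty$, for all but countably many $\phi$. The variable $X'_\infty$ has the law of $\sum_{x\in\omega}h_\phi(x)$, so we may integrate over $J$ by dominated convergence.

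For large $M$ we can therefore approximate $X'_\infty$ in $L^2(J\times\PP)$, within $\varepsilon$, by a finite sum of products of width at least $r$ in $\xi_{-l},\dots,\xi_l$. We may take the coefficients to be continuous, compactly supported functions of $(\phi,x_{-l},\dots,x_l)$. On $\Omega$ define $Q(\phi)$ by the same expression in the marked points of Lemma \ref{micro}, labelled from the origin. Its fourth moment is bounded by Proposition \ref{waves}, and $X'^2$ is uniformly integrable. So Lemma \ref{micro} gives (\ref{XQ}).
\end{proof}

\section{The form factor at a single time}

Let $t,t'$ be uniform in $\T$, independent of each other and of everything else. For continuous functions $f_1,f_2$ put
\[
\Lambda=\Re\bigl(Z_t(f_1)+Z_{t'}(f_2)\bigr),\qquad v_0=\tfrac12\bigl(\sigma^2_{t/V}(f_1)+\sigma^2_{t'/V}(f_2)\bigr).
\]

\begin{proposition}\label{key}
Let $\mathcal E$ be either $\G_{V,d}$ or its set of Ramanujan graphs. Then
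\[
\E\Bigl|\E\bigl[(e^{i\Lambda}-e^{-v_0/2})1_{\mathcal E}\bigm|t,t'\bigr]\Bigr|\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
By (\ref{sieve}) we may take $f_1,f_2$ smooth and supported in $J$. Choose an even integer $p$, then $r>p/(2c_p)$, then $\varepsilon\in(0,1)$, and finally $M,L,Q$ from Proposition \ref{approx}. Constants denoted by $C$ do not depend on these choices, while those implicit in $O(\cdot)$ may. Define
\[
\tilde Z_t(f)=\frac{\sqrt V}{\hat h(t/V)}\int f(\phi)e^{it\phi}Q(\phi)\,d\phi .
\]
By (\ref{W}), (\ref{XQ}) and Bessel's inequality,
\begin{equation}\label{close}
\|Z'(f_i)-\tilde Z(f_i)\|_\T\le C\varepsilon+o(1).
\end{equation}
Let $\tilde\Lambda=\Re(\tilde Z_t(f_1)+\tilde Z_{t'}(f_2))$. It equals $\sqrt V\int_Ja(\phi)Q(\phi)\,d\phi$ for a real function $a$ with $|a|\le C$.

\medskip\noindent\emph{Step 1: conditional moments.}
For $k\le p$,
\begin{equation}\label{moment}
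\E_*\tilde\Lambda^k=V^{k/2}\int_{J^k}\prod_la(\psi_l)\;\E_*\prod_lQ(\psi_l)\;d\psi_1\cdots d\psi_k .
\end{equation}
Call two angles \emph{linked} if they differ by at most $2L/V$. If two angles are not linked, their polynomials $Q$ use disjoint sets of marks.

Suppose that some $\psi_l$ is linked to no other angle. Expand each $Q$ into Hermite products. The expectation of each resulting term factorizes over the $M$ blocks. Every factor is bounded, and is within $O(V^{-c_p})$ of its Gaussian value by Proposition \ref{waves}. The Gaussian value is zero in each block on which the product taken from $Q(\psi_l)$ depends, and there are at least $r$ such blocks. These tuples therefore contribute $O(V^{k/2-rc_p})=o(1)$ to (\ref{moment}).

In the remaining tuples the links form at most $k/2$ clusters. Tuples with $c$ clusters have volume $O(V^{c-k})$, so only those consisting of $k/2$ pairs contribute in the limit. For these the expectation factorizes over the pairs, up to $O(V^{-c_p})$. Uniformly in $\G,t,t'$ we obtain
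\begin{equation}\label{wick}
\E_*\tilde\Lambda^k=1_{\{k\text{ even}\}}(k-1)!!\,v^{k/2}+o(1),\qquad
v=V\iint a(\phi)a(\psi)c(\phi,\psi)\,d\phi\,d\psi .
\end{equation}
Here $c(\phi,\psi)=\E_*Q(\phi)Q(\psi)$ for linked angles, and $c=0$ otherwise. The function $c$ is bounded.

\medskip\noindent\emph{Step 2: the conditional variance.}
Write $a$ as a sum of four exponentials. Then $v=\frac12(v_t(f_1)+v_{t'}(f_2))$ plus oscillating terms, where
\[
v_t(f)=\frac V{|\hat h(t/V)|^2}\iint f(\phi)\overline{f(\psi)}\,e^{it(\phi-\psi)}c(\phi,\psi)\,d\phi\,d\psi .
\]
Up to conjugation, the oscillating terms carry the phases $t(\phi+\psi)$, $t'(\phi+\psi)$ and $t\phi\pm t'\psi$. Apart from bounded factors, the first two are Fourier coefficients of bounded functions of $\phi+\psi$. The others are Fourier coefficients of functions of two variables with squared $L^2$ norm $O(V)$. By Bessel's inequality each term has mean square $O(1/V)$ over $(t,t')$.

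As in Step 1, $v_t(f)=\E_*|\tilde Z_t(f)|^2+o(1)$. Take any fixed partition of $[\tau_1,\tau_2]$ into intervals $\Delta$. Lemma \ref{smooth}, applied to $\G'$, and (\ref{close}) give
\[
\sum_\Delta\E\Bigl|\frac1V\sum_{t/V\in\Delta}v_t(f_i)-\int_\Delta\sigma_\tau^2(f_i)\,d\tau\Bigr|\le C\varepsilon+o(1),
\]
with $C$ independent of the partition. Since $c$ vanishes for $|\phi-\psi|>2L/V$, the function $v_t(f_i)$ is Lipschitz in $t/V$, uniformly in $V$ and $\G$. A fine enough partition therefore yields $\E|v-v_0|\le C\varepsilon+o(1)$.

Now $v_0\le C$, and $|v-v_0|\le\sqrt\varepsilon$ outside an event of probability at most $C\sqrt\varepsilon+o(1)$. Taylor's formula to order $p$, together with (\ref{wick}) and (\ref{close}), gives
\begin{equation}\label{char}
\limsup_{V\to\infty}\E\bigl|\E_*e^{i\Lambda'}-e^{-v_0/2}\bigr|\le C\sqrt\varepsilon+\frac{C^p}{(p/2)!}.
\end{equation}

\medskip\noindent\emph{Step 3: the Ramanujan condition.}
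The test vector $u_1$ is orthogonal to the constants, so $\mu_1'\ge\mu_1-2|\zeta_1|^2/V$. Also $\E_*|\zeta_1|^2=2M$. By exchangeability $\E|\mu_1'-\mu_1|=O(1/V)$, and the same holds for $\mu_{V-1}$. The limit laws in (F3) have no atoms. Hence $1_{\mathcal E}(\G')=1_{\mathcal E}(\G)$ with probability $1-o(1)$.

Evaluate the expectation in the proposition on $\G'$, and replace $1_{\mathcal E}(\G')$ by $1_{\mathcal E}(\G)$. Its upper limit is then bounded by the right side of (\ref{char}). It does not depend on $\varepsilon$ or $p$, so it is zero.
\end{proof}

\section{Application to the counting of periodic walks}

\begin{proof}[Proof of Theorem \ref{thm2}]
By (F3), Lemma \ref{smooth} and Proposition \ref{key} apply to either ensemble.

(i) Take $f_1=cf$ with $c\in\mathbb C$, and $f_2=0$. Integrate over $c$ against a Gaussian measure $\gamma$. We find that
\[
\int\Bigl|\E e^{i\Re(cZ_t(f))}-e^{-|c|^2\sigma^2_{t/V}(f)/4}\Bigr|\,d\gamma(c)
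\]
tends to zero on average over $t\in\T$. So it tends to zero uniformly once $o(V)$ periods are removed. This gives convergence in law along the remaining periods.

Put $e_t=\E|Z_t(f)|^2-\sigma^2_{t/V}(f)$. By Fatou's lemma, $e_t\ge-o(1)$ uniformly on the remaining periods, and $e_t\ge-C$ everywhere. By Lemma \ref{smooth} the average of $e_t$ over $\T$ tends to zero. Hence so does the average of $|e_t|$. Removing another $o(V)$ periods completes the proof of (i).

(ii) For continuous $\chi$ and $c\in\mathbb C$ consider
\[
\frac1{|\T|}\sum_{t\in\T}\chi(t/V)\Bigl(e^{i\Re(cZ_t(f))}-e^{-|c|^2\sigma_{t/V}^2(f)/4}\Bigr).
\]
Expand its mean square, and apply Proposition \ref{key} to the pairs $(cf,-cf)$ and $(\pm cf,0)$. The mean square tends to zero, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm2}(i) with $f=1$. By (\ref{bass}), the normalized count converges in law to $2\sigma_\tau(1)\Re\mathcal Z$, whose variance is $F_{COE}(\tau)$. Convergence in law and convergence of $\E|Z_t(1)|^2$ make $|Z_t(1)|^2$ uniformly integrable. Therefore $\var P_t/(Vq^t)\to F_{COE}(\tau)$. Finally $\E P_t=q^t(1+o(1))$ by (\ref{bass}).
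\end{proof}

\section{Discussion}

For small $\tau$ one has $F_{COE}(\tau)\sim2\tau$, the value given by independent Poisson counts of orbits. For large $\tau$ it saturates at $2$. Theorem \ref{thm1} shows that the periodic orbits of a random Ramanujan graph have the correlations needed to produce this entire crossover. Theorem \ref{thm2}(ii) shows that one typical graph already displays them. Along its sequence of periods, $|Z_t(1)|^2/\sigma^2_{t/V}(1)$ has a standard exponential distribution, as Prange's argument predicts.

The exceptional periods come from our use of mean square bounds in $t$, in particular for the ends of the band in (\ref{sieve}) and for the remainder $X'-Q$. To remove them one would have to show that these terms cannot add coherently at any single frequency. This remains open. The magnetic and weighted ensembles of \cite{OGS} are not treated here.

\appendix
\section{Gaussian waves}

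We prove Proposition \ref{waves}. The star--edge entropy inequality is that of Backhausz and Szegedy \cite{BS}. Adding noise with covariance $\Im(A-z)^{-1}$ and expanding the entropy at high noise is the method of \cite{HHW} for fourth moments. Lemma \ref{tensor} allows us to treat all orders.

For $\lambda\in I$, the \emph{Gaussian star} $(\Gamma_0,\dots,\Gamma_d)$ is centred, with variances $1$. Its covariances are $\E\Gamma_0\Gamma_a=\lambda/d$ and $\E\Gamma_a\Gamma_b=(\lambda^2-d)/(dq)$ for distinct $a,b\ge1$. It satisfies $\lambda\Gamma_0=\sum_{a\ge1}\Gamma_a$. We shall prove the following statement.

\begin{quote}
$(*)$ For each $m$ there is $c>0$ with this property. Let $\G\in\Omega$ and $\lambda_1,\dots,\lambda_m\in I$. Let the real vectors $u^1,\dots,u^m$ satisfy
\[
\langle u^i,u^l\rangle=V\delta_{il},\qquad\|u^i\|_\infty=O(\ell_V),\qquad\|(A-\lambda_i)u^i\|_\infty\le V^{-1/3}.
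\]
Then each fixed joint moment of their values on a uniform directed edge is within $O(V^{-c})$ of its value for independent Gaussian stars.
\end{quote}

This implies Proposition \ref{waves}. Assign each eigenvector to one of the $p$ intervals, and group the factors by interval and by endpoint. By polarization, the product within a group is a linear combination of powers of signed sums of its eigenvectors. The two sums belonging to one interval span at most two dimensions, and we choose an orthogonal basis of their span. By (F1a), the resulting $m\le2p$ normalized vectors satisfy the hypotheses of $(*)$. Replacing the eigenvalues in one interval by a common value changes the Gaussian moments by $O(V^{-1/2})$.

\subsection{An inequality for tensors on a star}

Let $\mathcal H_\lambda$ be the complex span of the $\Gamma_a$, with the Hermitian inner product given by covariance. Let $T$ be a $k$-linear form on $\mathcal H_{\lambda_1}\times\dots\times\mathcal H_{\lambda_k}$. Write $T_a$ for its restriction to the span of $\Gamma_0,\Gamma_a$ in every argument. Write $\hat T_a$ for the form obtained from $T_a$ by exchanging $\Gamma_0$ and $\Gamma_a$. Norms are Hilbert--Schmidt norms.

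\begin{lemma}\label{tensor}
For each $k\ge3$ there is $\gamma>0$ such that, for all $\lambda_1,\dots,\lambda_k\in I$ and all $T$,
\[
\|T\|^2-\frac12\sum_{a=1}^d\|T_a\|^2\ge\gamma\|T\|^2-\gamma^{-1}\sum_{a=1}^d\|T_a-\hat T_a\|^2 .
\]
\end{lemma}

\begin{proof}
Write $\lambda=s^{-1}+qs$ with $|s|^2=1/q$. The vectors $\Gamma_a-s\Gamma_0$, $1\le a\le d$, are orthogonal, with squared norm $(d^2-\lambda^2)/(dq)$. Normalize them to a basis $e_a$ of $\mathcal H_\lambda$. Exchanging $\Gamma_0$ and $\Gamma_a$ sends $e_a$ to $\hat e_a=s\sum_{b\ne a}e_b$. So $e_a,\hat e_a$ is an orthonormal basis for edge $a$.

By compactness it suffices to show that the left side is positive when $T\ne0$ and $T_a=\hat T_a$ for all $a$. Regard $T$ as a function on words in $\{1,\dots,d\}^k$. For $S\subset\{1,\dots,k\}$, let $\mathcal C(a,S)$ consist of the $q^{k-|S|}$ words with the letter $a$ exactly at the positions in $S$. The value of $T$ with $e_a$ at the positions in $S$ and $\hat e_a$ elsewhere is
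\[
T_a(S)=\prod_{l\notin S}s_l\sum_{w\in\mathcal C(a,S)}T(w).
\]
By Cauchy--Schwarz and the symmetry $T_a(S)=T_a(S^c)$,
\[
\|T\|^2=\sum_{a,S}\frac{|S|}k\sum_{w\in\mathcal C(a,S)}|T(w)|^2\ge\sum_{a,S}\frac{|S|}k|T_a(S)|^2=\frac12\sum_a\|T_a\|^2 .
\]

Suppose equality holds. Then $T$ is constant on each $\mathcal C(a,S)$ with $S\ne\emptyset$. Take a non-constant word beginning with $a$, and distinct letters $b,c\ne a$. Replace all letters other than $a$ by $b$. Then replace every $a$ but the first by $c$, and then every $c$ by $b$. None of these steps changes $T$, and they end at $ab\cdots b$. Also $T(ab\cdots b)=T(cb\cdots b)$. Thus $T$ has one value $T_*$ on all non-constant words.

The identity $|T_a(\{1\})|=|T_a(\{1\}^c)|$ reads $q^{(k-1)/2}|T_*|=q^{1/2}|T_*|$, so $T_*=0$. Finally
\[
|T(a\cdots a)|=|T_a(\emptyset)|\le q^{1-k/2}\max_b|T(b\cdots b)|
\]
for every $a$, which forces $T=0$.
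\end{proof}

\subsection{The entropy inequality}

We write $H$ for both discrete and differential entropy. Let $\sigma$ label the vertices from an alphabet of size $\lfloor V^{1/(4d+4)}\rfloor$. Let $\pi_\sigma$ be the law of the labels on a uniform star $(x_0,\dots,x_d)$ with randomly ordered neighbours. Let $\pi_\sigma^e$ be its marginal on $(x_0,x_1)$, and put $B(\sigma)=H(\pi_\sigma)-\frac d2H(\pi_\sigma^e)$.

In the pairing model, order the neighbours by half-edge, and fix the empirical law $\pi$ of the ordered stars. There are at most $e^{VH(\pi)}$ ways to assign star patterns with this law to the vertices. Suppose that $n_{ab}$ half-edges carry the label $a$ and require a partner labelled $b$. The probability that the pairing is compatible is at most
\[
\frac{\prod_{a,b}\sqrt{n_{ab}!}}{(dV-1)!!}\le\exp\Bigl(-\frac{dV}2H(\pi^e)+O(V^{1/4}\log V)\Bigr).
\]
There are $\exp O(V^{1/4}\log V)$ choices of $\pi$, and symmetrizing $\pi$ does not decrease its entropy. Hence $\E\sum_\sigma e^{-VB(\sigma)}\le\exp O(V^{1/4}\log V)$, also after conditioning on simplicity. By Markov's inequality we may require $\sum_\sigma e^{-VB(\sigma)}\le e^{\sqrt V}$ on $\Omega$. Jensen's inequality then shows that every random labelling of a graph in $\Omega$ satisfies
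\begin{equation}\label{ent}
V^{-1}H(\sigma)\le H(\E\pi_\sigma)-\frac d2\,\E H(\pi_\sigma^e)+V^{-1/2}.
\end{equation}

\subsection{Adding noise}

Fix $\G$ and $u=(u^1,\dots,u^m)$ as in $(*)$. Let $u_*$ be the values of $u$ on a uniform star, after subtracting $d^{-1}((A-\lambda_i)u^i)(x_0)$ from the value of $u^i$ at each neighbour. From now on $\Gamma$ denotes the collection of $m$ independent Gaussian stars. Then $u_*$ satisfies the same linear relations as $\Gamma$. The hypotheses of $(*)$ show that their first and second moments agree up to $O(V^{-1/4})$. We use the values at $x_0,\dots,x_{d-1}$ as coordinates, and a superscript $e$ for the marginal on $(x_0,x_1)$.

Let $\eta=V^{-\kappa}$, where $\kappa>0$ is small in terms of $d,m,c_0$ only. Let $\theta=V^{-\delta}$ for any fixed $\delta>0$. Put $\Gamma_\theta=\theta u_*+\sqrt{1-\theta^2}\,\Gamma$, with $\Gamma$ independent of $u_*$. We claim that the relative entropies satisfy
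\begin{equation}\label{deficit}
\mathcal D(\Gamma_\theta\|\Gamma)\le\frac d2\,\mathcal D(\Gamma_\theta^e\|\Gamma^e)+O(\eta^{1/6}).
\end{equation}

Put $z_i=\lambda_i+i\eta$ and $\epsilon_i^2=\eta/\Im g(z_i)$. Then $c\eta\le\epsilon_i^2\le C\sqrt\eta$, uniformly on $I$. Let $n^i$ be independent centred Gaussian vectors on the graph with covariances
\[
C_i=\frac{\Im(A-z_i)^{-1}}{\Im g(z_i)}=\epsilon_i^2\bigl((A-\lambda_i)^2+\eta^2\bigr)^{-1},
\]
and set $w=\theta u+\sqrt{1-\theta^2}\,n$. Describe $w$ on a star by its values at $x_0,\dots,x_{d-1}$ and the \emph{defects} $((A-\lambda_i)w^i)(x_0)$. This change of variables has Jacobian one.

On the tree, the covariances of $n^i$ on a star are integrals of polynomials of degree at most two against the probability measure $\nu_i(d\mu)=\epsilon_i^2\rho(\mu)|\mu-z_i|^{-2}d\mu$. We have
\[
\int(\mu-\lambda_i)^2d\nu_i=\epsilon_i^2(1+O(\eta)),\qquad\int|\mu-\lambda_i|\,d\nu_i=O(\epsilon_i^2\log V).
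\]
Divide the defects by $\epsilon_i$ and use (F1c). It follows that the law of $w$ on a uniform star is within $O(\eta^{1/5})$, in total variation, of the law of $(\Gamma_\theta,\mathsf e)$. Here $\mathsf e$ has independent $\mathcal N(0,(1-\theta^2)\epsilon_i^2)$ components and is independent of $\Gamma_\theta$.

Let $\sigma(x)$ be the cell containing $w(x)$ in a grid of mesh $\eta$, with one extra label for $|w(x)|>1/\eta$. The alphabet has size $O(\eta^{-2m})$. Since $\|C_i\|=O(\eta^{-3/2})$, the extra label has superpolynomially small probability. Therefore $H(\sigma)\ge H(w)-Vm\log\eta-o(1)$. By (F1b),
\[
V^{-1}H(w)=H(\mathsf e)-\sum_i\int\log|\mu-\lambda_i|\,\rho(\mu)\,d\mu+O(\eta).
\]

We turn to the right side of (\ref{ent}). Averaging the density of $(\Gamma_\theta,\mathsf e)$ over the cells changes it by $O(\sqrt\eta)$ in $L^1$. The densities in question are bounded by a power of $V$ and have negligible tails. So an error $O(\eta^{1/5})$ in total variation changes their entropies, or the discrete entropies, by $O(\eta^{1/5}\log V)$. Thus
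\[
H(\E\pi_\sigma)=H(\Gamma_\theta)+H(\mathsf e)-(d+1)m\log\eta+O(\eta^{1/6}).
\]

Next consider two edges in stars to which (F1c) applies. By the Gaussian maximal correlation inequality, events determined by $w$ on these two edges have covariance $O(\max|C_i(x,y)|)$, where $x$ and $y$ run over their respective endpoints. The average of $|C_i(x,y)|$ over all $x,y$ is at most $V^{-1/2}\|C_i\|$. So each entry of $\pi_\sigma^e$ has variance $O(V^{-1/2}\eta^{-3/2})$. For small $\kappa$ this gives $\E\|\pi^e_\sigma-\E\pi^e_\sigma\|_1\le\eta$, and hence
\[
\E H(\pi_\sigma^e)=H(\Gamma_\theta^e)-2m\log\eta+O(\eta^{1/6}).
\]

For one Gaussian star, put $\Delta=1-\lambda^2/d^2$. The covariance determinants of the star and of the edge are $\Delta^{d-1}d^{d-2}q^{-q}$ and $\Delta$. The Bass identity on the tree reads
\[
\int\log(s^{-1}+qs-\mu)\rho(\mu)\,d\mu=-\log s-\tfrac{d-2}2\log(1-s^2).
\]
Take real parts at $|s|^2=1/q$, where $|1-s^2|^2=(d^2-\lambda^2)/q^2$. For one star this gives
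\[
-\int\log|\mu-\lambda|\,\rho(\mu)\,d\mu=\frac{d-2}4\log(d^2-\lambda^2)-\frac q2\log q=H(\Gamma)-\frac d2H(\Gamma^e).
\]
Now substitute in (\ref{ent}). The terms $H(\mathsf e)$ and $\log\eta$ cancel, leaving
\[
H(\Gamma)-H(\Gamma_\theta)\le\frac d2\bigl(H(\Gamma^e)-H(\Gamma_\theta^e)\bigr)+O(\eta^{1/6}).
\]
The second moments of $\Gamma_\theta$ and $\Gamma$ agree up to $O(V^{-1/4})$, so this is (\ref{deficit}).

\subsection{Completion of the proof}

Let $1+\psi$ and $1+\psi^e$ be the densities of $\Gamma_\theta$ and $\Gamma^e_\theta$ relative to $\Gamma$ and $\Gamma^e$. In orthonormal coordinates, Mehler's formula reads
\[
1+\psi(y)=(1-\theta^2)^{-dm/2}\,\E\exp\frac{2\theta\,y\cdot u_*-\theta^2|y|^2-\theta^2|u_*|^2}{2(1-\theta^2)} .
\]
Since $|u_*|\le V^{o(1)}$, we have $\psi=o(1)$ for $|y|\le\log V$, and $1+\psi\le2e^{|y|}$ everywhere. With Gaussian $L^2$ norms it follows that
\begin{equation}\label{chi}
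\mathcal D(\Gamma_\theta\|\Gamma)=(\tfrac12+o(1))\|\psi\|^2+O(1/V),
\end{equation}
and likewise for the edge. The Hermite expansion gives
\[
\|\psi\|^2=\sum_{k\ge1}\frac{\theta^{2k}}{k!}\|T^{(k)}\|^2,\qquad
\|\psi^e\|^2=\sum_{k\ge1}\frac{\theta^{2k}}{k!}\|T_a^{(k)}\|^2\quad(1\le a\le d).
\]
Here $T^{(k)}$ assigns to $k$ linear functionals the mean, at $u_*$, of their Wick product with respect to $\Gamma$.

The first series is bounded even with $\sqrt\theta$ in place of $\theta$. So the terms with $k>1/\delta$ contribute $O(1/V)$. The terms $k=1,2$ contribute $O(V^{-1/2})$. A uniform directed edge is invariant under reversal, so $\|T_a^{(k)}-\hat T_a^{(k)}\|=O(V^{-1/4})$ for each fixed $k$. Apply Lemma \ref{tensor} to the finitely many remaining $k$, and to each choice of one of the $m$ stars in each argument. For some $\gamma>0$ we obtain
\[
\|\psi\|^2-\frac d2\|\psi^e\|^2\ge\gamma\|\psi\|^2-O(V^{-1/2}).
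\]
Together with (\ref{deficit}), (\ref{chi}) and $\|\psi^e\|\le\|\psi\|$, this gives $\|\psi\|^2=O(\eta^{1/6})$. Hence $\|T^{(k)}\|=O(V^{k\delta-\kappa/12})$.

The number $\kappa$ does not depend on $\delta$. For moments of order at most $k$ we may therefore take $\delta=\kappa/(24k)$. This proves $(*)$ with $c=\kappa/24$. \qed

\end{document}
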